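\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}

\title{Smooth Separation in the Stationary Prandtl Equations: \\ from the Blasius Layer to the Reversed Falkner--Skan Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

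\begin{document}

\maketitle

\begin{abstract}
We construct $C^\infty$ solutions of the stationary Prandtl system on the whole quarter plane which start as the Blasius layer, separate at a single point, contain reversed flow at every later station, and converge as $x \to \infty$ to any given reversed Falkner--Skan flow. More generally, a slowly varying pressure distribution can be prescribed up to one real number for each point of separation or reattachment, and these numbers are locally unique. With one separation point, the selected pressure is exactly the threshold at which the attached layer first separates. The main observation is that, modulo Prandtl's transposition, the linearized equation is a symmetric positive system on both sides of separation and across it.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Setup and Main Results}

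This paper concerns the stationary Prandtl system on the quarter plane,
\begin{align} \label{Pr}
\begin{aligned}
&u_P \p_x u_P + v_P \p_y u_P - \p_y^2 u_P = u_E \p_x u_E, \qquad \p_x u_P + \p_y v_P = 0, \qquad x, y > 0, \\
&u_P|_{y = 0} = v_P|_{y = 0} = 0, \qquad \lim_{y \to \infty} u_P(x, y) = u_E(x) > 0.
\end{aligned}
\end{align}
We write $u_P = \p_y \psi_P$ and $v_P = -\p_x \psi_P$. The system is forward parabolic in $x$ where $u_P > 0$ and backward parabolic where $u_P < 0$. The layer \emph{separates} when the wall shear $\p_y u_P(x,0)$ reaches zero.

We use G\"ortler's variables, \cite{Gortler},
\begin{align} \label{Gor}
e^{2s} = 2 \int_0^x u_E, \qquad \eta = e^{-s} u_E \, y, \qquad \psi_P = e^s f(s, \eta), \qquad \beta(s) = \frac{\mathrm{d}}{\mathrm{d} s} \log u_E.
\end{align}
With $' = \p_\eta$, the system \eqref{Pr} becomes
\begin{align} \label{main}
f' f_s' - f_s f'' = f''' + f f'' + \beta(s) (1 - f'^2), \qquad f|_{\eta = 0} = f'|_{\eta = 0} = 0, \qquad f'|_{\eta = \infty} = 1.
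\end{align}
Conversely, let $\beta$ be smooth, and equal to a constant less than $2$ near each of $s = \pm \infty$. Then $u_E = \exp \int \beta \ud s$ and $x = \int_{-\infty}^s e^{2r} u_E^{-1} \ud r$ turn a solution of \eqref{main} on $\R \times \R_+$ into a solution of \eqref{Pr}.

The solutions which do not depend on $s$ obey the Falkner--Skan equation
\begin{align} \label{FS}
F''' + F F'' + \beta (1 - F'^2) = 0, \qquad F(0) = F'(0) = 0, \qquad F'(\infty) = 1.
\end{align}
Let $\cB^j$ be the Hilbert space of functions $g$ such that $\eta^l \p_\eta^m g \in L^2(\R_+)$ for $l + m \le j$. By a \emph{profile} we mean a solution $(\beta, F)$ of \eqref{FS} without overshoot and with Gaussian decay:
\begin{align*}
-\tfrac12 < \beta < 2, \qquad |F'| < 1, \qquad e^{\eta^2/4}(1 - F') \in \cB^2.
\end{align*}
Its wall shear is $\tau = F''(0)$ and its displacement thickness is $\Delta = \int_0^\infty (1 - F') > 0$. The following picture is a familiar one. We prove it in Section \ref{sec:FS} because we need its nondegeneracy.

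\begin{proposition} \label{prop:curve}
The profiles form a single smooth curve. For some $\beta_\ast \in (-\frac12, 0)$, it consists of an attached branch $F^+_\beta$, $\beta_\ast < \beta < 2$, on which $\tau > 0$, a reversed branch $F^-_\beta$, $\beta_\ast < \beta < 0$, on which $\tau < 0$, and their common endpoint $F^\pm_{\beta_\ast}$. Near this endpoint $\tau$ is a coordinate on the curve, and $\beta = \beta_\ast + c \tau^2 + O(\tau^3)$ with $c > 0$.
\end{proposition}

Numerically $\beta_\ast \approx -0.1988$. The Blasius profile is $F_0^+$, and the profiles $F_\beta^-$ were found by Stewartson, \cite{Stewartson}. Iyer and Masmoudi took the latter as a model of the flow after separation, and proved the following.

\begin{theorem}[Iyer--Masmoudi, \cite{IM1}, \cite{IM2}, Informal Statement]
Consider a strip $1 < x < 1 + L$ of non-resonant length, and lateral data close to those of a reversed Falkner--Skan flow. After an adjustment of $4k + 1$ scalars in the data, there is a nearby solution of the Prandtl system with $k$ tangential derivatives.
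\end{theorem}

In this theorem backflow is already present at the inlet, and it is fed through the outlet. This leaves open the question behind the model: \emph{can an attached layer pass through separation and develop into a reversed Falkner--Skan flow?} Our first result says that it can, and that every reversed profile is reached in this way.

\begin{theorem}[From Blasius to Stewartson] \label{thm:A}
Fix any $\beta_\infty \in (\beta_\ast, 0)$ and let $n = \beta_\infty/(2 - \beta_\infty)$. There exist a smooth, nonincreasing $u_E > 0$ and a solution $\psi_P \in C^\infty((0, \infty) \times [0, \infty))$ of \eqref{Pr} with the following properties.
\begin{itemize}
\item For $x \le 1$, we have $u_E = 1$ and $\psi_P = \sqrt{2x} \, F_0^+(y/\sqrt{2x})$.
\item The wall shear has exactly one zero $x_s$, and this zero is simple. For $x \le x_s$ and $y > 0$, we have $u_P > 0$. For all $x > x_s$, $u_P$ is negative below, and positive above, a smooth curve which leaves the wall transversally at $x_s$.
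\item For large $x$, we have $u_E = c (x - x_0)^n$. If $\psi_{FS} = e^s F^-_{\beta_\infty}(\eta)$ is the corresponding self-similar reversed flow, then for some $\kappa > 0$,
\begin{align*}
\sup_{y > 0} |\psi_P - \psi_{FS}| + x^{\frac{1-n}{2}} \sup_{y > 0} |u_P - \p_y \psi_{FS}| = O(x^{-\kappa}) \qquad \text{as } x \to \infty.
\end{align*}
\end{itemize}
\end{theorem}

One cannot expect this for an arbitrary pressure, because Goldstein's square-root singularity at separation is stable, \cite{DGIM}. Our main theorem determines how much of the pressure can be prescribed when $\beta$ varies slowly.

\begin{definition} \label{def:it}
An \emph{itinerary} is a smooth function $b: \R \to [\beta_\ast, 2)$, constant near each of $\pm \infty$, with two properties. First, $b = \beta_\ast$ only at finitely many points $t_1 < \dots < t_N$, and $\p_t^2 b(t_j) > 0$. Second, $b < 0$ on $I = \bigcup_{j \text{ odd}} (t_j, t_{j+1})$, where $t_{N+1} = \infty$. We set
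\begin{align*}
F(t, \cdot) = F^-_{b(t)} \text{ for } t \in I, \qquad F(t, \cdot) = F^+_{b(t)} \text{ for } t \notin I, \qquad E(t, \eta) = e^{-(\eta - \Delta(t))^2/4},
\end{align*}
where $\Delta(t)$ is the displacement thickness of $F(t, \cdot)$.
\end{definition}

We fix any $\chi_1, \dots, \chi_N \in C_c^\infty(\R)$ with $\det (\chi_j(t_i)) \neq 0$, and consider \eqref{main} with
\begin{align} \label{beta}
\beta = b(t) + p(t) + \sum_{j = 1}^N \mu_j \chi_j(t), \qquad t = \eps s.
\end{align}
Here $p$ is a given perturbation and $\mu \in \R^N$. We regard $f$ as a function of $(t, \eta)$ and put
\begin{align*}
\| f - F \|_k := \| E^{-1} (f' - F') \|_{H^k_t(\R; \cB^2)}.
\end{align*}

\begin{theorem}[Existence and Codimension] \label{thm:B}
Given $b$ and $\chi_1, \dots, \chi_N$, there exist $\delta, \delta_1, C > 0$ such that the following holds whenever $\eps > 0$, $p \in C_c^\infty(\R)$ and $\sigma := \eps + \| p \|_{H^{150}} \le \delta$.
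\begin{itemize}
\item[(i)] There exist $\mu = \mu(\eps, p) \in \R^N$ and a solution $f \in C^\infty(\R \times [0, \infty))$ of \eqref{main}, \eqref{beta} with $|\mu| + \| f - F \|_6 \le C \sigma$. All the norms $\| f - F \|_k$ are finite, and they are $O(\eps)$ if $p = 0$.
\item[(ii)] No other pair $(\mu, f)$ with $|\mu| + \| f - F \|_4 \le \delta_1$ solves \eqref{main}, \eqref{beta}. Moreover, $|\mu(\eps, p) - \mu(\eps, \tilde p)| \le C \| p - \tilde p \|_{H^1}$ for any two perturbations as above.
\item[(iii)] The wall shear $f''(t, 0)$ has exactly $N$ zeros. They are simple and lie within $C \sigma$ of $t_1, \dots, t_N$. If $f''(t, 0) \ge 0$, then $f' > 0$ for $\eta > 0$. Otherwise $f' < 0$ on $(0, \eta_0(t))$ and $f' > 0$ on $(\eta_0(t), \infty)$. The curves $\eta = \eta_0(t)$ are smooth and meet the wall transversally.
\item[(iv)] We have $f = F$ on any half-line $t \le -T$ on which $b$ is constant and $p, \chi_1, \dots, \chi_N$ vanish. For some $\kappa > 0$, $\| f - F \|_{W^{2, \infty}_\eta} = O(e^{-(1 + \kappa) s})$ as $s \to + \infty$.
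\end{itemize}
\end{theorem}

Thus the pressures near $b$ which carry a solution near $F$ form a Lipschitz graph of codimension exactly $N$. The number of constraints does not grow with the number of derivatives, and there are no resonant lengths. The flow may start from a leading edge ($b(-\infty) = 0$) or from a stagnation point ($b(-\infty) = 1$). The backflow need not be weak, and the flow may separate and reattach any number of times.

For $N = 1$ the constraint has an intrinsic meaning. Let $(\beta, f)$ be given by Theorem \ref{thm:B}, with separation at $s = s_1$, and let $\tilde \beta(s)$ be a smooth function equal to $\beta$ near $-\infty$. An \emph{attached layer} on $(-\infty, S)$ is a solution $\tilde f$ of \eqref{main} for $\tilde \beta$, smooth for $\eta > 0$ and equal to $f$ near $s = -\infty$, such that: $\tilde f, \tilde f', \tilde f''$ are continuous up to the wall, $\tilde f''(s, 0) > 0$, $0 < \tilde f' \le 1$ for $\eta > 0$, and $\tilde f' \to 1$ as $\eta \to \infty$ locally uniformly in $s$. We do not assume that $\tilde \beta - \beta$ or $\tilde f - f$ is small.

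\begin{theorem}[Threshold] \label{thm:C}
Let $N = 1$, let $\delta$ be small enough, and let $\tilde f$ be an attached layer on $(-\infty, S)$.
\begin{itemize}
\item[(a)] If $\tilde \beta \le \beta$, then $S \le s_1$.
\item[(b)] If $\tilde \beta \ge \beta$, with strict inequality at some $s < s_1$, then $\tilde f$ does not separate: if $S$ is finite, then $\liminf_{s \uparrow S} \tilde f''(s, 0) > 0$.
\end{itemize}
\end{theorem}

In particular, if $\chi_1 \ge 0$, then $\mu(\eps, p)$ is the largest value of $\mu$ for which the layer driven by \eqref{beta} separates. At this value separation is $C^\infty$, and the layer continues for all $x$ as a reversed flow. Our proofs use the slow variation of $\beta$ in an essential way, and we make no claim about continuation past a Goldstein singularity.

\subsection{Related Literature}

The theory of attached layers is due to Oleinik, see \cite{OS}. Serrin, \cite{Serrin}, proved convergence to the Falkner--Skan profiles as $x \to \infty$ for favorable pressure gradients. Existence for \eqref{FS} was proved by Weyl, \cite{Weyl}, for $\beta \ge 0$, and by Hastings, \cite{Hastings}, on the reversed branch. Chen and Libby, \cite{CL}, studied numerically the eigenvalue problem of Lemma \ref{lem:gap} below.

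Goldstein, \cite{Goldstein}, described the singularity at separation formally. Rigorous results were obtained by Dalibard--Masmoudi, \cite{DM}, and Shen--Wang--Zhang, \cite{SWZ}. Recently, Duong--Ghoul--Iyer--Maekawa, \cite{DGIM}, constructed solutions whose wall shear vanishes like $(x_s - x)^{\ell/2}$ for each $\ell \ge 1$, under a constant pressure gradient. They expect the corresponding inflow data to have codimension $\ell - 1$. Theorem \ref{thm:B} gives this count for $\ell = 2$ in a different setting, where the pressure is varied. All of these works end at the separation point.

The works of Iyer--Masmoudi, \cite{IM1}, \cite{IM2}, and Dalibard--Marbach--Rax, \cite{DMR}, are the closest to ours. They treat the mixed-type problem on a bounded $x$-interval, on which the curve $\{ u_P = 0 \}$ stays away from the wall. Their orthogonality conditions come from the points where this curve meets the lateral boundaries. Our domain has no such points, and our constraints come from the points where the curve meets the wall.

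Regular separation was computed by Catherall and Mangler, \cite{CM}, who prescribed the displacement thickness instead of the pressure. The formal theory of marginal separation, due to Ruban, \cite{Ruban}, and Stewartson--Smith--Kaups, \cite{SSK}, predicts that the wall shear vanishes linearly at a critical value of one parameter. Theorems \ref{thm:B} and \ref{thm:C} confirm this for slowly varying $\beta$. The idea of reaching separation by moving slowly along a family of similarity solutions goes back to Fraenkel, \cite{Fraenkel}, who used Jeffery--Hamel flows for the Navier--Stokes equations in a channel. We know of no earlier construction of a Prandtl layer that joins an attached profile to a reversed one.

\subsection{Overview of Strategy for Theorem \ref{thm:B}}

\paragraph{\textsc{Prandtl's Transposition}} The equation in \eqref{main} is invariant under $f \mapsto f(s, \eta + A(s))$. Hence $A(s) f'$ solves the linearized equation for every function $A$. At separation this solution also satisfies the no-slip condition, which is why the no-slip problem degenerates there. We write a perturbation as $\theta + A f'$ with $\theta|_{\eta = 0} = \theta|_{\eta = \infty} = 0$, and solve for $\theta$ first, \emph{allowing it to slip}.

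\paragraph{\textsc{A Symmetric Positive System}} To leading order, $\theta$ solves $\cL \theta - \eps \cR \p_t \theta = G$. Here $\cL$ is the linearization of \eqref{FS}, and $\cR \theta = F' \theta' - F'' \theta$ is the von Mises unknown used in \cite{IM1}, \cite{IM2}. A Wronskian identity shows that the form $\int e^{\int F} \cL \theta \, \cR \phi \ud \eta$ is symmetric, whatever the sign of $F'$. We also show that $\cL$ is invertible along the whole Falkner--Skan curve, including the fold. The multiplier $e^{\int F} \cL \theta$ therefore produces a symmetric positive system in the sense of Friedrichs, \cite{Friedrichs}. The linear estimates do not require us to locate the curve $\{ u_P = 0 \}$.

\paragraph{\textsc{One Constraint at Each Zero of the Wall Shear}} The no-slip condition reads $\theta'(t, 0) + A(t) f''(t, 0) = 0$. It determines a smooth $A$ exactly when $\theta'(\cdot, 0)$ vanishes at the $N$ zeros of the wall shear. These conditions fix $\mu$.

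\paragraph{\textsc{The Iteration}} The linear estimates are uniform in $\eps$, but they lose derivatives in $t$. We close with a Nash--Moser iteration in the style of \cite{Moser} and \cite{SR}, using an approximate inverse as in \cite{Zehnder}.

\section{Results on the Falkner--Skan Equation} \label{sec:FS}

\subsection{Function Spaces}

For $a \ge 0$, we define
\begin{align*}
\cH^j_a := e^{-(\eta - a)^2/4} \cB^j, \qquad \cX_a := \{ \theta \in \cH_a^3 : \theta(0) = 0 \}, \qquad \cA_a := \p_\eta^2 + (\eta - a) \p_\eta.
\end{align*}
The inclusion $\cH_a^{j+1} \subset \cH_a^j$ is compact, and $\cH_0^j \subset \cH_a^j$. For each $j \ge 0$, the maps
\begin{align} \label{iso}
\p_\eta : \cH_a^{j+1} \to \cH_a^j, \qquad \cA_a : \{ \theta \in \cH_a^{j+2} : \theta(0) = 0 \} \to \cH_a^j
\end{align}
are isomorphisms. For the first, this is the weighted Hardy inequality for $-\int_\eta^\infty$. The second is conjugate, through the weight, to the harmonic oscillator $\p_\eta^2 - \frac14 (\eta - a)^2 - \frac12$ with a Dirichlet condition.

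For a solution of \eqref{FS} with $1 - F' \in \cH_0^2$, we write
\begin{align*}
u = F', \qquad \omega = F'', \qquad \rho = \exp \int_0^\eta F.
\end{align*}
Since $F - \eta + \Delta$ is integrable, $\rho$ is comparable to $e^{(\eta - \Delta)^2/2}$, and $\cH^0_\Delta = L^2(\rho \ud \eta)$. The equation reads $\cA_0 u = (\eta - F) \omega - \beta(1 - u^2)$. By \eqref{iso} and induction, $1 - u \in \cH_0^j$ for all $j$, and a family of solutions that is smooth in $\cH_0^2$ is smooth in every $\cH_0^j$.

\subsection{Shape and Compactness of Profiles}

\begin{lemma} \label{lem:shape}
Let $(\beta, F)$ be a profile.
\begin{itemize}
\item[(a)] The zeros of $\omega$ are simple. If $\tau \ge 0$, then $\omega > 0$ on $(0, \infty)$, and we set $\eta_0 = 0$. If $\tau \le 0$, then $\beta < 0$.
\item[(b)] If $\tau < 0$, then $\omega$ has one zero $\eta_m$, $u$ has one positive zero $\eta_0 > \eta_m$, and $u'' > 0$ on $[0, \eta_0]$.
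\item[(c)] We have $\omega'/\omega = O(\eta)$ as $\eta \to \infty$.
\item[(d)] Every solution of \eqref{FS} for which $(\beta, 1 - u)$ is close in $\R \times \cH_0^2$ to the given one is a profile.
\end{itemize}
\end{lemma}

\begin{proof}
Differentiating \eqref{FS} gives
\begin{align} \label{om}
\omega'' + F \omega' + (1 - 2 \beta) u \omega = 0,
\end{align}
so the zeros of $\omega$ are simple. The function $\tilde \omega = \rho^{1/2} \omega$ belongs to $L^2$ and solves
\begin{align} \label{tail}
\tilde \omega'' = V \tilde \omega, \qquad V = \tfrac14 F^2 + (2 \beta - \tfrac12) u.
\end{align}
Choose $R$ with $V \ge 1$ on $[R, \infty)$. There $\tilde \omega^2$ is convex and integrable, and it does not vanish on an interval. It is therefore positive and decreasing. As $u < 1$ and $u \to 1$, we get $\omega > 0$ on $[R, \infty)$. For $\eta \ge R$ we also get $1 - u \le \tilde \omega \int_\eta^\infty \rho^{-1/2} \lesssim \omega$, and (c) follows from \eqref{FS}. A nearby solution has $\Delta > 0$, $V > 0$ on $[R, \infty)$, $\omega(R) > 0$ and $|u| < 1$ on $[0, R]$. The same argument gives $\omega > 0$ on $[R, \infty)$, which proves (d).

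Next, $(\rho \omega)' = -\beta \rho (1 - u^2)$. So $\rho \omega$ is strictly increasing if $\beta < 0$ and nonincreasing if $\beta \ge 0$, and it is eventually positive. This gives (a) and the count of zeros in (b). Finally, $(\rho \omega')' = (2 \beta - 1) \rho u \omega$ by \eqref{om}. In case (b), the minimum of $\rho \omega'$ on $[0, \eta_0]$ is thus attained at $\eta_m$, where $\omega' = -\beta (1 - u^2) > 0$.
\end{proof}

\begin{lemma} \label{lem:comp}
Let $(\beta_i, F_i)$ be profiles with $\beta_i \to \beta < 2$. Assume that $\beta < 0$, or that $\tau_i \ge 0$ for all $i$. Then a subsequence converges to a profile, with $1 - u_i$ converging in $\cH_0^2$.
\end{lemma}

\begin{proof}
We have $\omega = \tau - F u + \int_0^\eta (u^2 - \beta(1 - u^2))$. As $|u_i| < 1$ on $[0, 1]$, the numbers $\tau_i$ are bounded. So a subsequence converges in $C^\infty_{loc}$ to a solution $F$ of the ODE with $|u| \le 1$.

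\vspace{1mm}
\noindent \textit{Step 1: $u$ is positive somewhere.} Suppose that $u \le 0$, and assume first that $\beta < 0$. Then $u$ cannot vanish on an interval, so the points $\eta_0$ of the profiles $F_i$ tend to infinity. By Lemma \ref{lem:shape}(b), $u$ is convex. For a reversed profile, between $\eta_0$ and the positive zero of $F$ we have $\omega' \ge |\beta| (1 - u^2)$, and hence $\omega^2 \ge \frac43 |\beta| u$. Integrating $\mathrm{d} F = u \ud u/\omega$ over this interval gives $\min F \ge -(3 |\beta|)^{-1/2}$. The limit $u$ is therefore convex, nonpositive and integrable. Thus $u \equiv 0$, a contradiction.

If $\beta \ge 0$, then $u_i \ge 0$. Hence $u \equiv 0$, $\beta = 0$ and $\tau_i \to 0$. The quantity $\frac12 \omega_i^2 + \beta_i (u_i - \frac13 u_i^3)$ has derivative $-F_i \omega_i^2 \le 0$, so $m_i := \sup \omega_i \to 0$. On the other hand,
\begin{align*}
\omega_i = F_i (1 - u_i) + \int_\eta^\infty (1 - u_i) \big( u_i + \beta_i (1 + u_i) \big).
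\end{align*}
At the point where $u_i = \frac12$, and for $\beta_i \ge -\frac18$, this gives $m_i \ge \frac{1}{4 m_i} \int_{1/2}^1 (1 - u) \ud u$. This is again a contradiction.

\vspace{1mm}
\noindent \textit{Step 2: Uniform decay.} Since $u_i$ increases wherever it is positive, Step 1 gives $F_i \ge c \eta - C$. So $R$ in the previous proof can be chosen uniformly, and $\omega_i \le C \rho_i^{-1/2}$ on $[R, \infty)$. It follows that $\Delta_i \le C$ and $F_i \ge \eta - C$. Now $V_i \ge \eta^2/16$ for large $\eta$, and comparison in \eqref{tail} gives $\tilde \omega_i \le C e^{-\eta^2/8}$. Thus $|\omega_i| \le C e^{-\eta^2/3}$, and $1 - u_i \to 1 - u$ in $\cH_0^2$.

If $u = \pm 1$ at some point, then $\omega = 0$ there and $u \equiv \pm 1$ by ODE uniqueness. So $|u| < 1$. Multiplying \eqref{FS} by $u$ gives $\int \omega^2 = (\beta + \frac12) \int u (1 - u^2)$, so $\beta \neq -\frac12$.
\end{proof}

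\subsection{The Linearized Operator}

We define
\begin{align*}
\cL \theta := \theta''' + F \theta'' - 2 \beta u \theta' + \omega \theta, \qquad \cR_h \theta := h \theta' - h' \theta, \qquad \cR := \cR_u.
\end{align*}
By \eqref{om}, $\cL u = 0$. The next lemma applies in particular to $M = \cL$, $h = u$, $\varrho = \rho$.

\begin{lemma} \label{lem:W}
Let $M = \p_\eta^3 + a_2 \p_\eta^2 + a_1 \p_\eta + a_0$ have coefficients in $L^2_{loc}$, let $\varrho' = a_2 \varrho$, and let $M h = 0$. For $h, \phi, \theta \in H^3_{loc}$, the Wronskian $W = W(h, \phi, \theta)$ satisfies
\begin{align} \label{Wid}
(\varrho W)' = \varrho \, ( M \theta \, \cR_h \phi - M \phi \, \cR_h \theta ).
\end{align}
Suppose in addition that $h \in W^{2, \infty}$, $h(0) = 0$, $\varrho$ is comparable to $e^{(\eta - a)^2/2}$, and $M$ maps $\cX_a$ to $\cH_a^0$. Then the form $\int_0^\infty \varrho \, M \theta \, \cR_h \phi \ud \eta$ is symmetric on $\cX_a$.
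\end{lemma}

\begin{proof}
By row operations, $W' + a_2 W$ is the determinant with rows $(h, \phi, \theta)$, $(h', \phi', \theta')$ and $(0, M \phi, M \theta)$. This is \eqref{Wid}. For $\phi, \theta \in \cX_a$, the function $\varrho W$ and its derivative are integrable, so it tends to zero at infinity. It vanishes at $\eta = 0$ because the first row does.
\end{proof}

Let $U = \cR \theta$, $q = U/\omega = u \theta'/\omega - \theta$ and $Z = \omega \theta'' - \omega' \theta'$. Taking $M = \cL$, $h = u$ and $\phi = 1$ in \eqref{Wid} gives the first of the following identities, and the second is immediate:
\begin{align} \label{qZ}
(\rho Z)' = \rho \omega (\cL \theta + U), \qquad q' = \frac{u Z}{\omega^2}.
\end{align}
Where $u \neq 0$, the relation $U'/u = \theta'' - u'' \theta/u$ and \eqref{om} also give
\begin{align} \label{SL}
\cL \theta = \frac{1}{\rho} \Big( \frac{\rho U'}{u} \Big)' + \Big( \frac{u''}{u^2} - 2 \beta \Big) U.
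\end{align}
If $\theta \in \cX_\Delta$, then $\rho Z q = \rho U (\theta'' - \theta' \omega'/\omega)$ is integrable near infinity, by Lemma \ref{lem:shape}(c). If moreover $\tau \ge 0$, then $q(0+) = 0$, since $u/\omega \to 0$ at the wall.

\begin{lemma}[Spectral gap] \label{lem:gap}
Let $(\beta, F)$ be a profile, and let $\theta \in \cX_\Delta$ solve $\cL \theta = \lambda \cR \theta$. Assume that $-1 \le \lambda \le 0$, or that $\tau \ge 0$ and $\lambda \ge -1$. Then $\theta = 0$.
\end{lemma}

\begin{proof}
It suffices to show that $U$ vanishes on an interval. Indeed, $\theta = c u$ then holds everywhere by ODE uniqueness, and $c = 0$ by the decay of $\theta$. On $(\eta_0, \infty)$, \eqref{qZ} gives
\begin{align*}
(\rho Z q)' = (1 + \lambda) \rho U^2 + \frac{\rho u Z^2}{\omega^2} \ge 0.
\end{align*}
As $\rho Z q$ is integrable near infinity, $Z q \le 0$ on this interval. If $\tau \ge 0$, then $\rho Z q$ also vanishes at $\eta_0 = 0$, so it vanishes identically. Thus $Z = 0$, and $q = q(0+) = 0$.

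Let $\tau < 0$. We claim that $U(\eta_\ast) = 0$ for some $\eta_\ast \in [\eta_m, \eta_0]$. Otherwise we may assume that $U > 0$ on this interval, so that $Z(\eta_0) \le 0$. By \eqref{qZ}, $\rho Z$ is nondecreasing there. Hence $Z \le 0$, and $q' \ge 0$ because $u \le 0$. This is impossible, as $q \to + \infty$ when $\eta \downarrow \eta_m$.

We now have $U(0) = U(\eta_\ast) = 0$. On $(0, \eta_\ast)$, Lemma \ref{lem:shape} gives $u < 0$ and $u''/u^2 - 2 \beta - \lambda > 0$. By \eqref{SL}, $U$ has neither a positive maximum nor a negative minimum there. So $U = 0$ on $(0, \eta_\ast)$.
\end{proof}

\begin{lemma} \label{lem:inv}
For every profile and for $a \in \{0, \Delta\}$, the map $\cL : \cX_a \to \cH_a^0$ is an isomorphism. Let $\Theta \in \cX_0$ solve $\cL \Theta = -(1 - u^2)$. If $\tau = 0$, then $\beta \Theta'(0) > 0$.
\end{lemma}

\begin{proof}
By \eqref{iso}, $\cA_a \p_\eta$ is bijective from the hyperplane $\{ \theta'(0) = 0 \}$ of $\cH_a^3$ to $\cH_a^0$. So it has index zero on the hyperplane $\cX_a$. The operator $\cL$ is a compact perturbation of it, and is injective by Lemma \ref{lem:gap}.

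Let $\tau = 0$ and take $\theta = \Theta$ in \eqref{qZ}. Then $Z(0) = \beta \Theta'(0)$ and $(\rho Z)' = \rho \omega (\omega q - (1 - u^2))$. If $Z(0) \le 0$, then $Z$ and $q$ are negative for small $\eta > 0$. By \eqref{qZ}, $\rho Z$ and $q$ then decrease for all $\eta > 0$. This contradicts the integrability of $\rho Z q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
The left-hand side of \eqref{FS} is a smooth map of $(\beta, u) \in \R \times (1 + \cH_0^2)$, $u(0) = 0$, with values in $\cH_0^0$. A variation of $F$ can be written uniquely as $\theta + A u$, where $A$ is its value at infinity, $\theta \in \cX_0$, and $\theta'(0) + A \tau = 0$. The differential of the map is $\cL (\theta - \dot \beta \Theta)$. By Lemma \ref{lem:inv}, $(\tau, \Theta'(0)) \neq 0$. So the differential is onto, and its kernel is spanned by
\begin{align*}
\dot \beta = \tau, \qquad \dot F = \tau \Theta - \Theta'(0) u, \qquad \text{for which} \quad \dot \tau = \tau \Theta''(0) + \beta \Theta'(0).
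\end{align*}
By the implicit function theorem and Lemma \ref{lem:shape}(d), the profiles form a one-dimensional manifold. Where $\tau \neq 0$, $\beta$ is a coordinate. Where $\tau = 0$, $\tau$ is a coordinate and $\beta$ has a nondegenerate local minimum.

The Blasius profile is the only profile with $\beta = 0$, see \cite{Weyl}. By Lemma \ref{lem:comp}, it can be continued with $\tau > 0$ to all $\beta \in (0, 2)$. It can also be continued downward, until it meets a profile with $\tau = 0$ at some $\beta_\ast \in (-\frac12, 0)$. Beyond this fold, $\tau < 0$ and $\beta$ increases. The branch cannot meet $\tau = 0$ again, since such a point is a local minimum of $\beta$. By Lemma \ref{lem:comp} it covers $(\beta_\ast, 0)$. The same continuation joins any profile to the Blasius profile, so there are no others.
\end{proof}

\section{The Prandtl Equations near the FS Curve}

\subsection{The $(t, \eta)$ Coordinates}

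Fix an itinerary $b$. Near the fold, $\beta - \beta_\ast$ is the square of a local coordinate on the curve of profiles. Near $t_j$, $b - \beta_\ast$ is the square of a smooth function with a simple zero. Since Definition \ref{def:it} changes branch at $t_j$, the path $F(t, \cdot)$ is smooth, and its wall shear $\bar \tau(t)$ has a simple zero at each $t_j$. Moreover, $E^{-1} e^{-\eta^2/4}$ decays exponentially because $\Delta > 0$. Hence $E^{-1}(1 - F')$ is a smooth function of $t$ with values in each $\cB^j$, and it is constant near $\pm \infty$. From now on $\cL$, $\rho$, $\Theta$ and $\cA = \cA_{\Delta(t)}$ refer to the profile $F(t, \cdot)$.

Let $\cB^j_D = \{ g \in \cB^j : g(0) = 0 \}$ and $H^\infty = \bigcap_k H^k$. We look for
\begin{align*}
f = F + d, \qquad d = \int_0^\eta E w, \qquad w \in H^\infty(\R; \cB^2_D).
\end{align*}
The boundary conditions then hold, and \eqref{main} becomes $\cP = 0$, where
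\begin{align*}
\cP := f''' + f f'' + \beta (1 - f'^2) - \eps (f' f_t' - f_t f'').
\end{align*}
We write $\| \cdot \|_k$ for the $H^k_t(\R)$ norm of a function with values in a Hilbert space, and we set
\begin{align*}
\bv := (w, \mu, p, \eps), \qquad \| \bv \|_k := \| w \|_k + |\mu| + \| p \|_k + \eps, \qquad \Phi(\bv) := E^{-1} \cP.
\end{align*}
In this section and the next, $\bv$ is smooth and $\| \bv \|_6 \le \delta_0$, where $\delta_0$ is small and depends only on $b$ and the $\chi_j$. Implicit constants may depend on $k$, but not on $\bv$. In particular they do not depend on $\eps$.

Let $\ba(t) = (w, w_t, \beta - b, \eps)(t) \in \cB_D^2 \times \cB_D^2 \times \R^2$. We call a function of $t$ a \emph{coefficient} if it has the form $\mathcal{N}(t, \ba(t))$, where $\mathcal{N}$ is a fixed map from $\R \times \{ |\ba| < c \}$ to a Banach space, bounded together with all its derivatives. We use repeatedly the interpolation inequality
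\begin{align} \label{interp}
\| g_1 \|_{l + j} \| g_2 \|_{m + k - j} \lesssim \| g_1 \|_{l} \| g_2 \|_{m + k} + \| g_1 \|_{l + k} \| g_2 \|_{m}, \qquad 0 \le j \le k.
\end{align}
The chain rule, Sobolev embedding and \eqref{interp} give, for any coefficient,
\begin{align} \label{coef}
\| \mathcal{N}(t, \ba) - \mathcal{N}(t, 0) \|_{C^k} \lesssim \| \bv \|_{k+2}, \qquad \| \mathcal{N}(t, \ba) g \|_k \lesssim \| g \|_k + \| \bv \|_{k+2} \| g \|_0.
\end{align}

Since $F(t, \cdot)$ solves \eqref{FS} with $\beta = b(t)$, we have
\begin{align} \label{Pexp}
\cP - \cA d' = (F - \eta + \Delta + d) d'' + F'' d - b (2 F' + d') d' + (\beta - b)(1 - f'^2) - \eps (f' f_t' - f_t f'').
\end{align}
Note that $E_t/E = O(1 + \eta)$. So each term on the right is the product of a factor in $W^{1, \infty}_\eta$ and a factor in $\cH^1_\Delta$. Thus $E^{-1}(\cP - \cA d')$ is a coefficient with values in $\cB^1$, and $\Phi$ is one with values in $L^2$. Both are polynomials in $\ba$ which vanish at $\ba = 0$. Their only term free of $w$, $w_t$ and $\beta - b$ is $O(\eps)$ and compactly supported in $t$. By Leibniz's rule and \eqref{interp}, for $\bv_1 = (w_1, \mu_1, p_1, 0)$ with $\| \bv_1 \|_2 \le 1$,
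\begin{align} \label{Phi}
\| \Phi(\bv) \|_k \lesssim \| \bv \|_{k+1}, \quad \| D \Phi(\bv) \bv_1 \|_0 \lesssim \| \bv_1 \|_1, \quad \| \Phi(\bv + \bv_1) - \Phi(\bv) - D \Phi(\bv) \bv_1 \|_1 \lesssim \| \bv_1 \|_2^2.
\end{align}

\subsection{The Transposition Mode}

The derivative of $\cP$ with respect to $f$ is
\begin{align*}
L \theta = B \theta - \eps \cR_{f'} \theta_t, \qquad B \theta := \theta''' + (f + \eps f_t) \theta'' - (2 \beta f' + \eps f_t') \theta' + f'' \theta.
\end{align*}
As $\cR_{f'} f' = 0$, we have $L(A f') = A \p_\eta \cP$ for every $A = A(t)$, in the sense of distributions. We cannot use $A f'$ as a variation of $f$, because it has one $\eta$ derivative too few. We therefore define, with the inverse from \eqref{iso},
\begin{align*}
r := \cA^{-1} \cP, \qquad h := f' - r = F' - \cA^{-1} (\cP - \cA d').
\end{align*}
Then $\| E^{-1} r \|_{H^k(\R; \cB^2)} \lesssim \| \Phi(\bv) \|_k$. By \eqref{Pexp}, $E^{-1}(h - F')$ is a coefficient with values in $\cB_D^3$ which vanishes at $\ba = 0$. Set
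\begin{align*}
\tilde L \theta := B \theta - \eps \cR_h \theta_t.
\end{align*}
Since $A \p_\eta \cP = \p_\eta \cA (A r)$, we obtain
\begin{align} \label{shift}
L(\theta + A h) = \tilde L \theta - \eps \cR_r \theta_t - (L - \p_\eta \cA)(A r).
\end{align}
The last operator is of lower order, and its coefficients are bounded:
\begin{align} \label{lower}
(L - \p_\eta \cA) \phi = (f + \eps f_t - \eta + \Delta) \phi'' - (1 + 2 \beta f' + \eps f_t') \phi' + f'' \phi - \eps \cR_{f'} \phi_t.
\end{align}

\subsection{The Symmetrizer}

To apply Lemma \ref{lem:W}, we correct $\cL$ so that it annihilates $h$. By Lemma \ref{lem:shape}(a) and the compactness of the path $F$, we have $\mathsf{n} := h^2 + h'^2 + h''^2 \ge c > 0$ if $\delta_0$ is small. Also $E^{-1} \cL h = E^{-1} \cL (h - F')$ is a coefficient with values in $L^2$ which vanishes at $\ba = 0$. Define
\begin{align*}
M := \cL - \frac{\cL h}{\mathsf{n}} \big( h'' \p_\eta^2 + h' \p_\eta + h \big), \qquad \varrho := \rho \exp \Big( - \int_0^\eta \frac{h'' \cL h}{\mathsf{n}} \Big).
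\end{align*}
Then $M h = 0$, and $M$, $h$, $\varrho$ satisfy all the hypotheses of Lemma \ref{lem:W} with $a = \Delta(t)$.

We pass to the fixed Hilbert space $X := \cB_D^3$ by writing $\theta = E g$. Then $E^{-1} \tilde L (E g) = \mathsf{B} g - \eps \mathsf{R} g_t$, where
\begin{align*}
\mathsf{B} g := E^{-1} \big( B(E g) - \eps \cR_h(E_t g) \big), \qquad \mathsf{R} g := E^{-1} \cR_h (E g).
\end{align*}
We also put $\mathsf{M} g := \varrho E \, M(E g)$. The weight $\varrho E^2$ is a coefficient with values in $L^\infty_\eta$, bounded below. So $\mathsf{B}$ and $\mathsf{M}$ are coefficients with values in the bounded operators $X \to L^2$, and $\mathsf{R}$ is one with values in the bounded operators $\cB^1 \to L^2$. Finally, we define two operators on $X$:
\begin{align*}
\mathsf{S} := \mathsf{M}^\ast \mathsf{R}, \qquad \mathsf{C} := \mathsf{M}^\ast \mathsf{B}.
\end{align*}

\begin{lemma} \label{lem:sym}
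If $\delta_0$ is small, the following hold uniformly in $t$ and $\bv$. The operator $\mathsf{M}$ is an isomorphism, $\mathsf{S}$ is symmetric, and $\langle (\mathsf{C} + \frac{\eps}{2} \mathsf{S}_t) g, g \rangle_X \ge c \| g \|_X^2$. For each $\alpha > 0$,
\begin{align} \label{Ehr}
\| \mathsf{S}_t g \|_X \le \alpha \| g \|_X + C_\alpha \| \mathsf{S} g \|_X.
\end{align}
\end{lemma}

\begin{proof}
The symmetry is Lemma \ref{lem:W}. At $\ba = 0$, we have $\mathsf{M} g = \rho E \cL (E g)$ and $\langle \mathsf{C} g, g \rangle_X = \int \rho |\cL(E g)|^2$. Invertibility and positivity thus follow from Lemma \ref{lem:inv}, \eqref{coef} and $\eps \le \delta_0$.

We have $\| \mathsf{S}_t g \|_X \lesssim \| g \|_{\cB^1}$ and $\| \mathsf{R} g \|_{L^2} \lesssim \| \mathsf{S} g \|_X$. So it remains to prove $\| g \|_{\cB^1} \le \alpha \| g \|_X + C_\alpha \| \mathsf{R} g \|_{L^2}$. If this fails, there is a sequence of triples $(t, \bv, g)$ with $\| g \|_X = 1$, $\| g \|_{\cB^1} \ge \alpha$ and $\mathsf{R} g \to 0$. Along a subsequence, $\Delta(t)$ converges, $g$ converges in $\cB^1$, and $h$ and $E g$ converge in $C^2_{loc}$. The limits $h$ and $\theta \neq 0$ satisfy
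\begin{align*}
h \theta' = h' \theta, \qquad h^2 + h'^2 + h''^2 \ge c, \qquad h(\infty) = 1, \qquad \theta(\infty) = 0.
\end{align*}
The zeros of $h$ are isolated, and $\theta/h$ is constant between them. The constants on the two sides of a zero agree, because $\theta \in C^2$ and $(h', h'') \neq 0$ there. Hence $\theta$ is a multiple of $h$, and so $\theta = 0$. This is a contradiction.
\end{proof}

\subsection{The Linear Problem with Slip}

\begin{proposition} \label{prop:slip}
For every $G \in H^\infty(\R; L^2)$, there is a unique $g \in H^\infty(\R; X)$ such that $\tilde L (E g) = E G$. It satisfies
\begin{align} \label{tame}
\| g \|_k \lesssim \| G \|_k + \| \bv \|_{k+3} \| G \|_0, \qquad k \ge 0.
\end{align}
\end{proposition}

\begin{proof}
The equation is equivalent to the case $\nu = 0$ of
\begin{align*}
\mathsf{T}_\nu g := -\nu g_{tt} - \eps \mathsf{S} g_t + \mathsf{C} g = \mathsf{M}^\ast G.
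\end{align*}
By Lemma \ref{lem:sym} and integration by parts,
\begin{align} \label{coer}
\int_\R \langle \mathsf{T}_\nu g, g \rangle_X \ud t \ge \nu \| g_t \|_0^2 + c \| g \|_0^2.
\end{align}
This gives uniqueness. For $\nu > 0$, the Lax--Milgram theorem gives a solution in $H^1(\R; X)$. It lies in $H^\infty$ by the equation, and it satisfies \eqref{tame} for $k = 0$.

Let $k \ge 1$ and $g_k = \p_t^k g$. Leibniz's rule and \eqref{coef} give
\begin{align} \label{diffk}
\mathsf{T}_\nu g_k = k \eps \mathsf{S}_t g_k + J_k, \qquad \| J_k \|_0 \lesssim I_k := \| \mathsf{M}^\ast G \|_k + \sum_{j = 1}^k (1 + \| \bv \|_{j+3}) \| g \|_{k-j}.
\end{align}
By \eqref{coer},
\begin{align*}
\sqrt{\nu} \| g_{k+1} \|_0 + \| g_k \|_0 \lesssim \eps \| \mathsf{S}_t g_k \|_0 + I_k.
\end{align*}
Since $\eps$ is fixed and $k$ is arbitrary, we cannot absorb the first term on the right by the smallness of $\eps$. Instead, \eqref{diffk} at order $k - 1$ gives $\eps \| \mathsf{S} g_k \|_0 \lesssim \nu \| g_{k+1} \|_0 + I_k$. Hence, by \eqref{Ehr},
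\begin{align*}
\eps \| \mathsf{S}_t g_k \|_0 \le \alpha \| g_k \|_0 + C_{\alpha, k} \big( \nu \| g_{k+1} \|_0 + I_k \big).
\end{align*}
Choosing $\alpha$ and then $\nu$ small in terms of $k$, we get $\| g \|_k \lesssim I_k$. Induction on $k$, with \eqref{interp} and \eqref{coef}, gives \eqref{tame} for all $\nu \le \nu_k$. A weak limit as $\nu \to 0$ is the desired solution.
\end{proof}

\section{Derivation of Constraints}

We now restore the no-slip condition.

\begin{proposition} \label{prop:inv}
If $\delta_0$ is small, there is a linear map $\Psi(\bv) : G \mapsto (\dot w, \dot \mu, 0, 0)$, defined on $H^\infty(\R; L^2)$ and with $\dot w \in H^\infty(\R; \cB_D^2)$, such that
\begin{align} \label{Psi1}
\| \Psi(\bv) G \|_k &\lesssim \| G \|_{k+1} + \| \bv \|_{k+4} \| G \|_1, \qquad k \ge 0, \\ \label{Psi2}
\| D \Phi(\bv) \Psi(\bv) G - G \|_0 &\lesssim \| \Phi(\bv) \|_1 \| G \|_2.
\end{align}
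If $\Phi(\bv) = 0$, then $\Psi(\bv) D \Phi(\bv) \bv_1 = \bv_1$ for every smooth $\bv_1 = (w_1, \mu_1, 0, 0)$.
\end{proposition}

\begin{proof}
\textit{Step 1: Division by the wall shear.} The function $\tilde \tau(t) := h'(t, 0)$ is a coefficient, equal to $\bar \tau$ at $\ba = 0$. By \eqref{coef}, $\| \tilde \tau - \bar \tau \|_{C^1} \lesssim \| \bv \|_3$. So $\tilde \tau$ has exactly $N$ zeros $\tilde t_i = t_i + O(\| \bv \|_3)$. Moreover $|\tilde \tau_t| \ge c$ on fixed intervals around the $t_i$, and $|\tilde \tau| \ge c$ outside of them. Let $\gamma \in H^\infty(\R)$ vanish at each $\tilde t_i$. On the $i$th interval,
\begin{align*}
\frac{\gamma(t)}{\tilde \tau(t)} = \frac{\int_0^1 \gamma_t(\tilde t_i + \xi (t - \tilde t_i)) \ud \xi}{\int_0^1 \tilde \tau_t(\tilde t_i + \xi (t - \tilde t_i)) \ud \xi}.
\end{align*}
By Minkowski's inequality, the $H^k$ norm of the numerator is $\lesssim \| \gamma \|_{k+1}$. The denominator is bounded away from zero, and its $C^k$ norm is $\lesssim 1 + \| \bv \|_{k+3}$. Therefore,
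\begin{align} \label{div}
\| \gamma/\tilde \tau \|_k \lesssim \| \gamma \|_{k+1} + \| \bv \|_{k+3} \| \gamma \|_1.
\end{align}

\noindent \textit{Step 2: Independence of the constraints.} We have $\p_{\mu_j} \cP = \chi_j (1 - f'^2)$. Use Proposition \ref{prop:slip} to solve $\tilde L \Theta_j = -\chi_j (1 - f'^2)$. Then $\| E^{-1} \Theta_j \|_k \lesssim 1 + \| \bv \|_{k+3}$. By the definition of $\Theta$, the function $E^{-1} \tilde L (\Theta_j - \chi_j \Theta)$ is a coefficient which vanishes at $\ba = 0$, and it is compactly supported in $t$. Hence $\| E^{-1}(\Theta_j - \chi_j \Theta) \|_1 \lesssim \delta_0$, and
\begin{align*}
\Theta_j'(\tilde t_i, 0) = \chi_j(t_i) \, \Theta'(t_i, 0) + O(\delta_0).
\end{align*}
By Lemma \ref{lem:inv}, $\Theta'(t_i, 0) \neq 0$. So this $N \times N$ matrix is uniformly invertible.

\vspace{1mm}
\noindent \textit{Step 3: Definition of $\Psi$.} Let $\theta = \tilde L^{-1}(E G) + \sum_j \dot \mu_j \Theta_j$, where $\dot \mu$ is the unique vector for which
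\begin{align} \label{constraint}
\theta'(\tilde t_i, 0) = 0, \qquad i = 1, \dots, N.
\end{align}
Set $A = -\theta'(\cdot, 0)/\tilde \tau$ and $\dot w = E^{-1} (\theta + A h)'$. Then $\dot w(t, 0) = 0$ and $\int_0^\eta E \dot w = \theta + A h$. By \eqref{tame} and \eqref{div},
\begin{align*}
|\dot \mu| \lesssim \| G \|_1, \qquad \| E^{-1} \theta \|_{k+1} + \| A \|_k \lesssim \| G \|_{k+1} + \| \bv \|_{k+4} \| G \|_1.
\end{align*}
Since $E^{-1} h'$ is a coefficient with values in $\cB^2$, this proves \eqref{Psi1}. By \eqref{shift},
\begin{align*}
D \Phi(\bv) \Psi(\bv) G - G = -E^{-1} \big( \eps \cR_r \theta_t + (L - \p_\eta \cA)(A r) \big).
\end{align*}
By \eqref{lower}, the norm of the right-hand side in $L^2(\R; L^2)$ is $\lesssim \| E^{-1} r \|_1 (\| E^{-1} \theta \|_1 + \| A \|_1)$. This proves \eqref{Psi2}.

\vspace{1mm}
\noindent \textit{Step 4: Left inverse.} If $\Phi(\bv) = 0$, then $r = 0$, $h = f'$ and $\tilde L = L$. Given $\bv_1$, write $\int_0^\eta E w_1 = \theta + A h$, where $A = \int_0^\infty E w_1$. By \eqref{iso}, $E^{-1} \theta \in H^\infty(\R; X)$. Let $G = D \Phi(\bv) \bv_1$. Then \eqref{shift} and the uniqueness in Proposition \ref{prop:slip} give $\theta = \tilde L^{-1}(E G) + \sum_j (\mu_1)_j \Theta_j$. Also $\theta'(\cdot, 0) = -A \tilde \tau$, so \eqref{constraint} holds. Step 3 therefore returns $\bv_1$.
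\end{proof}

\section{Proof of Main Results}

Theorem \ref{thm:B} will follow from two lemmas. The first solves the nonlinear problem, and the second describes the solution at the two ends.

\begin{lemma} \label{lem:NM}
Let $\bv_0 = (0, 0, p, \eps)$, and let $\sigma = \| \bv_0 \|_{150}$ be small. There exists a smooth $\bv = (w, \mu, p, \eps)$ with $\Phi(\bv) = 0$ and $\| \bv \|_6 \lesssim \sigma$. If $p = 0$, then $\| \bv \|_k \lesssim \eps$ for every $k$.
\end{lemma}

\begin{lemma} \label{lem:ends}
The solution given by Lemma \ref{lem:NM} satisfies Theorem \ref{thm:B}(iv).
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:NM}]
Let $\Lambda_0 = 2$ and $\Lambda_{l+1} = \Lambda_l^{3/2}$. Let $\Pi_l$ restrict the $w$ component to the $t$-frequencies $\langle \xi \rangle \le \Lambda_l$, and leave the other components unchanged. We iterate
\begin{align*}
\bv_{l+1} = \bv_l - \Pi_l \Psi(\bv_l) \Phi_l, \qquad \Phi_l := \Phi(\bv_l).
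\end{align*}
For a constant $K \ge 1$ chosen below, we claim that
\begin{align} \label{ind}
\| \bv_l \|_6 \le \delta_0, \qquad \| \Phi_l \|_0 \le K \sigma \Lambda_l^{-12}.
\end{align}
This holds for $l = 0$ if $K$ is large. Assume that it holds for all $l \le m$.

By \eqref{Phi} and \eqref{Psi1}, $\| \Psi(\bv_l) \Phi_l \|_k \lesssim \| \bv_l \|_{k+4}$. So $\| \bv_{l+1} \|_k \le C_k \Lambda_l^4 \| \bv_l \|_k$ for $k \ge 4$. Since $\prod_{i < l} \Lambda_i^4 \le \Lambda_l^8$ and $C_k^l \lesssim \Lambda_l$, we get
\begin{align} \label{high}
\| \bv_l \|_k \lesssim \Lambda_l^9 \| \bv_0 \|_k, \qquad k \ge 4, \quad l \le m.
\end{align}
Interpolating between \eqref{ind} and \eqref{high} gives, for $k \ge 1$,
\begin{align} \label{mid}
\| \Phi_l \|_k \lesssim \| \Phi_l \|_0^{20/21} \| \Phi_l \|_{21 k}^{1/21} \lesssim K \Lambda_l^{-11} \| \bv_0 \|_{\max(150, 21 k + 1)}.
\end{align}
By \eqref{Psi1} it follows that, with $k' = \max(150, 21 k + 22)$,
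\begin{align} \label{incr}
\| \bv_{l+1} - \bv_l \|_k \lesssim K \Lambda_l^{-2} \| \bv_0 \|_{k'}, \qquad l \le m.
\end{align}
For $k = 6$ we have $k' = 150$. Thus $\| \bv_{m+1} \|_6 \lesssim K \sigma$, which is at most $\delta_0$ for small $\sigma$.

Next, by \eqref{Phi}, \eqref{Psi1} and \eqref{Psi2},
\begin{align*}
\| \Phi_{m+1} \|_0 &\lesssim \| \Phi_m \|_3^2 + \| (1 - \Pi_m) \Psi(\bv_m) \Phi_m \|_1 \\
&\lesssim K^2 \sigma^2 \Lambda_m^{-22} + \Lambda_m^{-27} \| \bv_m \|_{32} \lesssim (K^2 \sigma + 1) \sigma \Lambda_{m+1}^{-12}.
\end{align*}
Taking $K$ large and then $\sigma$ small closes the induction. By \eqref{incr}, $\bv_l$ converges in every norm to a zero of $\Phi$ with the stated bounds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ends}]
We work in the variable $s$, on a half-line where $\beta = b$ is constant. There $F$ is a fixed profile with $\tau \neq 0$. Write $d = \theta + A F'$ with $\theta(s, \cdot) \in \cX_\Delta$. The no-slip condition gives $A = -\theta'(\cdot, 0)/\tau$, and \eqref{main} becomes
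\begin{align*}
\cL \theta - \cR \theta_s = \mathcal{Q} := (\beta d' + d_s') d' - (d + d_s) d''.
\end{align*}
All norms and inner products in this proof are those of $L^2(\rho \ud \eta)$. Let $\zeta = \cL \theta$ and $\mathcal{K} = \cR \cL^{-1}$, so that $\mathcal{K} \zeta_s = \zeta - \mathcal{Q}$. By Lemma \ref{lem:inv}, $\| d' \| + \| d'' \| \lesssim \| \zeta \|$. Hence $\| \mathcal{Q} \| \le \gamma(s) \| \zeta \|$, where $\gamma \lesssim \| w(t) \|_{\cB^2} + \| w_t(t) \|_{\cB^2}$. In particular $\gamma \le \frac12$, and $\gamma \to 0$ as $|s| \to \infty$.

The operator $\mathcal{K}$ is compact, and it is self-adjoint by Lemma \ref{lem:W}. Therefore $\mathcal{E} := -\langle \mathcal{K} \zeta, \zeta \rangle$ satisfies
\begin{align} \label{Lyap}
\mathcal{E}_s \le -2 (1 - \gamma) \| \zeta \|^2, \qquad \mathcal{E} \to 0 \text{ as } |s| \to \infty.
\end{align}
The nonzero eigenvalues of $\mathcal{K}$ are the numbers $1/\lambda$ for which $\cL \theta = \lambda \cR \theta$ has a nonzero solution in $\cX_\Delta$.

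At the upstream end $\tau > 0$, so $\mathcal{K} \le 0$ by Lemma \ref{lem:gap}. Then $\mathcal{E}$ is nonnegative, nonincreasing, and zero at $-\infty$. Thus $\mathcal{E} = 0$, and \eqref{Lyap} gives $\zeta = 0$, that is, $d = 0$.

At the downstream end, Lemma \ref{lem:gap} gives $\mathcal{K} \ge -(1 + 3 \kappa)^{-1}$ for some $\kappa > 0$. Together with \eqref{Lyap}, this gives
\begin{align*}
\int_s^\infty \| \zeta \|^2 \le \mathcal{E}(s) \le \frac{\| \zeta(s) \|^2}{1 + 3 \kappa}.
\end{align*}
So $\mathcal{E}_s \le -2 (1 + 2 \kappa) \mathcal{E}$ for large $s$, and $\int_s^\infty \| \zeta \|^2 = O(e^{-2(1 + 2 \kappa) s})$. All the $s$ derivatives of $\zeta$ are bounded. Interpolating on $[s, s+1]$, we obtain $\| \zeta(s) \| = O(e^{-(1 + \kappa) s})$. This norm controls $\| d \|_{W^{2, \infty}_\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Lemma \ref{lem:NM} gives a solution which is smooth in $t$ with values in $H^3_{loc}([0, \infty))$. The equation expresses $f'''$ through lower $\eta$ derivatives, so $f \in C^\infty$. This proves (i), and (iv) is Lemma \ref{lem:ends}.

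For (ii), let $\bv$ be this solution and suppose that $\Phi(\bv + \bv_1) = 0$, where $\bv_1 = (w_1, \mu_1, p_1, 0)$ and $\| \bv_1 \|_4$ is small. The last identity of Proposition \ref{prop:inv} extends by density to $w_1 \in H^2$. Together with \eqref{Psi1} and \eqref{Phi}, it gives
\begin{align*}
\| \bv_1 \|_0 \lesssim \| p_1 \|_1 + \| \bv_1 \|_2^2 \lesssim \| p_1 \|_1 + \| \bv_1 \|_4 \| \bv_1 \|_0.
\end{align*}
Hence $\| \bv_1 \|_0 \lesssim \| p_1 \|_1$, which contains both assertions.

For (iii), we have $f' = h$. So the wall shear is the function $\tilde \tau$ of Proposition \ref{prop:inv}, and $f' - F' = O(\sigma)$ in $C^2_\eta$, uniformly in $t$. Choose $R$ with $F' \ge \frac34$ for $\eta \ge R$, so that $f' \ge \frac12$ there. For $t$ in a fixed neighborhood of $t_j$, there is $\eta_1 > 0$ such that $F''' \ge c$ on $[0, \eta_1]$ and $F', F'' \ge c$ on $[\eta_1, R]$. The same bounds hold for $f$ with $c/2$, and the sign of $f'$ follows from its convexity on $[0, \eta_1]$. For the remaining $t$, the zeros of $F'$ and $F''$ in $[0, R]$ are uniformly simple by Lemma \ref{lem:shape}, and $f'$ and $f''$ have the same sign pattern. In both cases,
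\begin{align} \label{mono}
f'' > 0 \quad \text{on } (\eta_0(t), R],
\end{align}
where we set $\eta_0 = 0$ if there is no backflow. The implicit function theorem, applied to the smooth function $f'/\eta$, shows that the zero curves are smooth up to the wall. They are transversal to it because the zeros of $\tilde \tau$ are simple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose an itinerary with $N = 1$ and $t_1 = 0$, such that $b = 0$ for $t \le -1$, $b < 0$ for $t > -1$, and $b = \beta_\infty$ for $t \ge 1$. Let $\chi_1$ be supported in $(-\frac12, \frac12)$, with $\chi_1(0) = 1$. Apply Theorem \ref{thm:B} with $p = 0$. For small $\eps$ we have $\beta \le 0$, so $u_E = \exp \int_{-\infty}^s \beta$ is nonincreasing. After a translation in $s$, the region $t \le -1$ corresponds to $x \le 1$. For large $s$, $u_E$ is a multiple of $e^{\beta_\infty s}$, and $x - x_0$ is a multiple of $e^{(2 - \beta_\infty) s}$ for some $x_0$. Thus $u_E = c (x - x_0)^n$, and $e^s$ is a multiple of $(x - x_0)^{(1 + n)/2}$. The assertions now follow from (iii), (iv) and \eqref{Gor}, with a smaller $\kappa$.
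\end{proof}

We turn finally to the threshold. The point is that the forward-moving part of the separated flow is an attached layer with blowing, and hence a subsolution.

\begin{proof}[Proof of Theorem \ref{thm:C}]
In this proof $u = f'$ and $\omega = f''$.

\vspace{1mm}
\noindent \textit{Step 1: Two signs.} We have $u \omega_s = \omega'' + (f + f_s) \omega' + (1 - 2 \beta) u \omega$. In the region $\eta \ge R$ this equation is forward parabolic. There $\omega$ decays as $\eta \to \infty$, and it is positive on $\eta = R$ and near $s = -\infty$. By the maximum principle and \eqref{mono}, $\omega > 0$ and $0 < u < 1$ for all $\eta > \eta_0$.

Let $Q(s) = -f(s, \eta_0) \ge 0$. This function is $C^1$, with $Q_s = -f_s(s, \eta_0)$, and it vanishes for $s \le s_1$. We claim that $Q + Q_s \ge 0$. Since $\bar \tau_t(t_1) < 0$, we have $f_t'' < 0$, and hence $f_t \le 0$, in a fixed neighborhood of $(t, \eta) = (t_1, 0)$. This proves the claim for $t \le t_1 + c$. For larger $t$, $Q$ is bounded below by a positive constant and $Q_s = O(\eps)$.

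\vspace{1mm}
\noindent \textit{Step 2: Comparison.} For $\eta \ge \eta_0$ we use the von Mises variables $\varphi = f + Q$ and $Y(s, \varphi) = u^2$. Then $Y_\varphi = 2 \omega$, $Y_{\varphi \varphi} = 2 \omega'/u$, and
\begin{align*}
Y_s = \sqrt{Y} \, Y_{\varphi \varphi} + (\varphi - Q - Q_s) Y_\varphi + 2 \beta (1 - Y).
\end{align*}
Define $\tilde Y$ from $\tilde f$ in the same way, with $Q = 0$. The difference $z = \tilde Y - Y$ solves
\begin{align*}
\mathcal{D} z := z_s - \sqrt{\tilde Y} z_{\varphi \varphi} - \varphi z_\varphi - a z = 2 (\tilde \beta - \beta)(1 - Y) + (Q + Q_s) Y_\varphi, \qquad a := \frac{Y_{\varphi \varphi}}{\sqrt{Y} + \sqrt{\tilde Y}} - 2 \tilde \beta.
\end{align*}
We have $u \gtrsim \min(1, (\eta - \eta_0)^2)$ and $\varphi \le u \, (\eta - \eta_0)$, so $\sqrt{Y} \gtrsim \min(1, \varphi^{2/3})$. On a compact subinterval of $(-\infty, S)$, $\tilde Y$ is comparable to $\min(1, \varphi)$, and hence $|a| \lesssim 1 + \varphi^{-7/6}$.

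The function $g = \sqrt{\varphi/(1 + \varphi)}$ is concave, $\varphi g_\varphi \le g$, and $-\sqrt{\tilde Y} g_{\varphi \varphi} \gtrsim \varphi^{-1}$ for small $\varphi$. Thus $\mathcal{D}(e^{K s} g) > 0$ for large $K$. The quotient $z/(e^{K s} g)$ vanishes near $s = -\infty$, and tends to zero as $\varphi \to 0$ and as $\varphi \to \infty$. By the maximum principle, $z \ge 0$ as long as $\mathcal{D} z \ge 0$, and $z \le 0$ as long as $\mathcal{D} z \le 0$.

In case (a), this gives $\tilde f''(s, 0) \le f''(s, 0)$ for $s < \min(S, s_1)$, and so $S \le s_1$. In case (b), it gives $z \ge 0$ and $\tilde f''(s, 0) \ge \omega(s, \eta_0)$ for all $s < S$. The right-hand side is continuous, and positive for $s \neq s_1$. This proves (b) unless $S = s_1$.

\vspace{1mm}
\noindent \textit{Step 3: The case $S = s_1$.} Since $\tilde \beta > \beta$ somewhere upstream, the strong maximum principle gives $z > 0$ for $\varphi > 0$ and $s_1 - 2 \ell \le s < s_1$, if $\ell > 0$ is small. As $\omega'(s_1, 0) = -\beta(s_1) > 0$, we may also assume that $Y_{\varphi \varphi} \ge 0$ for these $s$ and for $\varphi \le 2 \varphi_0$. There $a$ is bounded below. So for large $K$, $\hat z = e^{K s} z$ is a supersolution of $\mathcal{D}_0 := \p_s - \sqrt{\tilde Y} \p_\varphi^2 - \varphi \p_\varphi$.

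Let $g_1 = \varphi + \varphi^{4/3}$. Since $\tilde Y \ge Y$, we have $\sqrt{\tilde Y} \p_\varphi^2 g_1 \ge \alpha > 0$ for $\varphi \le 1$. Decrease $\varphi_0 \le 1$ so that $g_1(\varphi_0) \le \alpha \ell$. On $[\frac12 \varphi_0, 2 \varphi_0]$, the operator $\mathcal{D}_0$ is uniformly parabolic up to $s_1$. Comparison with a small multiple of $e^{-K_1 s} (\varphi - \frac12 \varphi_0)^2 (2 \varphi_0 - \varphi)^2$, with $K_1$ large, gives $\hat z(s, \varphi_0) \ge c_1 g_1(\varphi_0)$ on $[s_1 - 2 \ell, s_1)$ for some $c_1 > 0$.

For $\bar s \in [s_1 - \ell, s_1)$, the function $c_1 (g_1 - \alpha (\bar s - s))$ is a subsolution of $\mathcal{D}_0$. It lies below $\hat z$ on the parabolic boundary of $[\bar s - \ell, \bar s] \times [0, \varphi_0]$. Hence $\hat z(\bar s, \varphi) \ge c_1 \varphi$, and $\tilde f''(\bar s, 0) \ge \frac12 c_1 e^{-K s_1}$. This completes the proof.
\end{proof}

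\end{document}
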